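\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[linktocpage]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\title[Effective equidistribution for almost all orbits of nilflows]{A short proof of effective equidistribution for almost all orbits of higher step nilflows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Kim's bound for ergodic averages along almost all orbits of Diophantine nilflows. The proof needs no transversality condition on the Lie algebra, and it gives the rate $T^{-1/2+\epsilon}$ on every nilmanifold, whatever the step. It consists of a mean square estimate, obtained from a single commutation relation, and a dyadic decomposition of time.
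\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A theorem of B. Green and T. Tao \cite{GT12} gives a polynomial rate of equidistribution for Diophantine nilflows. L. Flaminio and G. Forni \cite{FF14} obtained an explicit exponent, of order $k^{-2}$ in the step $k$, for almost all orbits on quasi-Abelian nilmanifolds. M. Kim \cite{K20} carried their method over to Lie algebras satisfying a transversality condition. Here we reprove Kim's theorem, in a stronger form, by an elementary argument.

We keep the Diophantine condition of those two papers. Write $\norm{u}_\Z$ for the distance from $u\in\R$ to $\Z$. For $\alpha\in\R^n$, $L\in\N$ and $\delta>0$, put
\[
R_\alpha(L,\delta)=\{q\in\Z \mid |q|\le L \text{ and } \norm{q\alpha_i}_\Z\le\delta^{1/n}\text{ for }1\le i\le n\}.
\]
Given $\nu\ge1$, we write $\alpha\in D_n(\nu)$ if there is a constant $C_0\ge 1$ with
\begin{equation}\label{eq:Dn}
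\#R_\alpha(L,\delta)\le C_0\max\{L^{1-1/\nu},L\delta\}\qquad\text{for all }L\in\N,\ \delta>0.
\end{equation}
We denote by $\norm{\cdot}_s$ the usual $L^2$-Sobolev norm of order $s$.

\begin{theorem}\label{main}
Let $M$ be any compact nilmanifold of dimension $d$ on $n+1$ generators. Let $(\phi_X^t)$ be a nilflow on $M$ whose toral projection has frequency vector $(1,\alpha)$, where $\alpha\in D_n(\nu)$ for some $\nu\ge1$. Fix an integer $s>\lceil n\nu/2\rceil+2+d/2$. For every $\epsilon>0$ there is a positive function $K_\epsilon\in L^2(M)$ such that, for almost every $x\in M$, the bound
\[
\left|\frac1T\int_0^T f\circ\phi_X^t(x)\,dt\right|\le K_\epsilon(x)\,T^{-\frac12+\epsilon}\norm{f}_s
\]
holds simultaneously for all $T\ge1$ and all $f\in C^\infty(M)$ of zero average.
\end{theorem}

On a non-Abelian nilmanifold, the exponent $1/2$ cannot be increased if $K_\epsilon$ is to lie in $L^2(M)$; see the remark at the end of Section~\ref{sec:mean}.

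The exponent in \cite[Theorem 1.1]{K20} is $1/(3S_\n(k))$. Here $k$ is the step, $n_j$ counts the basis elements of step $j$, and $S_\n(k)$ is the positive integer
\[
S_\n(k)=(n_1-1)(k-1)+n_2(k-2)+\dots+n_{k-1}.
\]
That theorem also assumes the transversality condition and $\nu\le k/2$. It is therefore contained in the following corollary.

\begin{corollary}\label{cor}
Let $M$ have step $k\ge2$. Under the hypotheses of Theorem~\ref{main}, for every $\epsilon>0$ there is a positive function $K_\epsilon$, lying in $L^p(M)$ for all $p\in[1,2]$, such that for almost every $x\in M$, all $T\ge1$ and all $f\in C^\infty(M)$ of zero average,
\[
\left|\frac1T\int_0^T f\circ\phi_X^t(x)\,dt\right|\le K_\epsilon(x)\,T^{-\frac{1}{3S_\n(k)}+\epsilon}\norm{f}_s .
\]
The same bound holds with $(k-1)(k^2+k-3)$ in place of $S_\n(k)$, as stated for strictly triangular nilmanifolds in \cite[Corollary 1.2]{K20}.
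\end{corollary}

The proofs in \cite{FF14,K20} estimate each orbit segment in terms of its close returns. They use Kirillov theory, the cohomological equation, the scaling of invariant distributions and a Sobolev trace theorem, and only then average over the initial point. We average over the initial point first, and none of these tools is needed. The ergodic integral up to time $T$ has mean square $O(T)$, because correlations are integrable in time on each nontrivial Fourier mode of the central torus when $k\ge2$. A dyadic decomposition turns this into an almost everywhere bound. Besides Fourier series, we use only the basic facts on lattices recalled in \S\ref{sec:background} and the Sobolev embedding theorem.

The ingredients have a long history. The commutation relation that we use underlies the classical results on the Lebesgue spectrum of nilsystems \cite{AGH63,P70}; see \cite{ARS23} for a recent account. The form $\lambda([X,Y])$ on $\n\times\n_{k-1}$ and its role as a small divisor come from Flaminio and Forni \cite{FF07}. Lemma~\ref{lem:mode} is a simple instance of the commutator method for decay of matrix coefficients (cf.\ \cite{RT21}). The dyadic argument is that of Rademacher and Menshov, in the form given by G\'al and Koksma \cite{GK50}; see \cite{CCGM23} for a related application to ergodic means of shift operators. Summing over an orthonormal basis of a Sobolev space, to treat all test functions at once, is a device used in \cite{EMV09}. Our contribution is to combine these ideas and to check that \eqref{eq:Dn} gives the required bound on small divisors. We have not found Theorem~\ref{main} in the literature.

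\medskip
\textbf{Open problem.} Theorem~\ref{main} answers Problem 2 of \cite{K20}, which asks for a bound on arbitrary nilmanifolds, in the almost everywhere sense. Our method does not identify the exceptional points. In particular, it does not address Problem 1 of \cite{K20}, which asks for the exponent $1/(3S_\n(k))$ at \emph{every} point, and it does not recover the bounds for all points proved there in step 3.
\medskip

Section~\ref{sec:nil} fixes notation. Section~\ref{sec:dio} bounds the small divisors, and Section~\ref{sec:mean} proves the mean square estimate. Theorem~\ref{main} and Corollary~\ref{cor} are deduced in Section~\ref{sec:bounds}.

\section{Nilflows on higher step nilmanifolds}\label{sec:nil}

This section collects standard material. We write $e(u)=e^{2\pi iu}$. The letters $C$ and $c$ denote positive constants that may change from line to line. They may depend on $M$, on $X$ and on the norms chosen, but never on a function, a point, a time or a frequency.

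\subsection{Nilpotent Lie groups and lattices}\label{sec:background}
Let $N$ be a connected, simply connected, $k$-step nilpotent Lie group with Lie algebra $\n$. Put $\n_1=\n$, $\n_{j+1}=[\n,\n_j]$ and $N_j=\exp\n_j$. Then $[\n_i,\n_j]\subset\n_{i+j}$, and $\n_k$ is central. If $k\ge2$, the Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{eq:comm}
\exp V\exp Y=\exp Y\exp V\exp[V,Y]\qquad(V\in\n,\ Y\in\n_{k-1}).
\end{equation}

Let $\Gamma\subset N$ be a lattice. We use the following facts of Malcev's theory \cite[Chapter 5]{CG90}. For each $j$, the group $\Gamma_j=\Gamma\cap N_j$ is a cocompact lattice in $N_j$, the set $\log\Gamma_j$ spans $\n_j$, and the image of $\Gamma$ in $N/N_j$ is a cocompact lattice.

A linear form on $\n$ is \emph{horizontal} if it vanishes on $\n_2$ and takes integer values on $\log\Gamma$. A linear form on $\n_k$ is \emph{vertical} if it takes integer values on $\log\Gamma_k$. The forms of either kind make up a discrete group. We fix a Euclidean norm on $\n$ and write $|\cdot|$ for the dual norms.

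\subsection{Nilmanifolds and nilflows}
Let $M=\Gamma\backslash N$, with its invariant probability measure $\mu$. The nilflow of $X\in\n$ and its ergodic integrals are
\[
\phi^t(x)=\phi^t_X(x)=x\exp(tX),\qquad I_Tf(x)=\int_0^Tf(\phi^tx)\,dt .
\]
The image of $\log\Gamma$ in $\n/\n_2\simeq\R^{n+1}$ is a lattice. The \emph{frequency vector} of the flow lists the coordinates of $X \bmod \n_2$ in a basis of this lattice. In the dual basis, the horizontal forms are the vectors of $\Z^{n+1}$.

\begin{definition}
The element $X$ is \emph{Diophantine of exponent} $\tau>0$ if $|\ell(X)|\ge c|\ell|^{-\tau}$ for every horizontal form $\ell\ne0$.
\end{definition}

If $k\ge2$, then $M'=\Gamma N_k\backslash N$ is a $(k-1)$-step nilmanifold with the same horizontal forms as $M$. The flow projects to the nilflow on $M'$ generated by $X\bmod\n_k$, and this element is Diophantine of exponent $\tau$ whenever $X$ is.

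\subsection{Sobolev norms and Fourier series}
Fix a basis $V_1,\dots,V_d$ of $\n$, regarded as vector fields on $M$. For an integer $r\ge0$, let $\mathcal D_r$ be the family of products $V_{i_1}\cdots V_{i_j}$ with $0\le j\le r$, and set
\[
\norm{f}_r^2=\sum_{D\in\mathcal D_r}\int_M|Df|^2\,d\mu .
\]
Thus $\norm{\cdot}_0$ is the $L^2$ norm. Another basis gives an equivalent norm. By the Sobolev embedding theorem,
\begin{equation}\label{eq:sob}
\sup_M|Df|\le C\norm{f}_s\qquad(D\in\mathcal D_r,\ s>r+d/2).
\end{equation}

The torus $N_k/\Gamma_k$ acts on $M$, and its characters correspond to the vertical forms $\lambda$. Fourier series along this action give an orthogonal decomposition $L^2(M)=\bigoplus_\lambda H_\lambda$, where
\[
H_\lambda=\{f\in L^2(M)\mid f(x\exp Z)=e(\lambda(Z))f(x)\text{ for all }Z\in\n_k\}.
\]
Since $N_k$ is central, the projections $f\mapsto f_\lambda$ preserve smoothness and commute with the action of $N$. Hence, for smooth $f$,
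\begin{equation}\label{eq:parseval}
\norm{f}_r^2=\sum_\lambda\norm{f_\lambda}_r^2,\qquad
\norm{I_Tf}_0^2=\sum_\lambda\norm{I_Tf_\lambda}_0^2 .
\end{equation}
If $Z\in\n_k$ is a unit vector with $\lambda(Z)=|\lambda|$, then $Zf_\lambda=2\pi i|\lambda|f_\lambda$. So for each fixed $p\in\N$,
\begin{equation}\label{eq:freq}
|\lambda|^p\norm{f_\lambda}_2\le C\norm{f_\lambda}_{p+2}.
\end{equation}

\section{Diophantine estimates}\label{sec:dio}

In this section we pass from the counting condition \eqref{eq:Dn} to a lower bound for horizontal forms, and from there to a lower bound for vertical forms.

\begin{lemma}\label{lem:count}
If $X$ has frequency vector $(1,\alpha)$ with $\alpha\in D_n(\nu)$, then $X$ is Diophantine of exponent $n\nu$.
\end{lemma}

\begin{proof}
The horizontal form $(m_0,m)\in\Z\times\Z^n$ takes the value $m_0+m\cdot\alpha$ at $X$. The case $m=0$ is trivial. For $m\ne0$, it suffices to prove that $\eta:=\norm{m\cdot\alpha}_\Z\ge c|m|_1^{-n\nu}$, where $|m|_1=\sum_i|m_i|$.

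Put $\rho=(4C_0|m|_1)^{-1}$ and $L=\lceil\rho^{-n\nu}\rceil$. Then $L^{1-1/\nu}\le L\rho^n$, so \eqref{eq:Dn} gives
\[
\#R_\alpha(L,\rho^n)\le C_0L\rho^n .
\]
Consider the cubes $Q_q=q\alpha+[0,\rho]^n\subset\T^n$ for $1\le q\le L$, each of measure $\rho^n$. If $Q_q$ meets $Q_{q'}$, then $q-q'\in R_\alpha(L,\rho^n)$. No point therefore lies in more than $C_0L\rho^n$ cubes, and their union has measure at least $1/C_0$.

On the other hand, every point $y$ of the union satisfies
\[
\norm{m\cdot y}_\Z\le L\eta+|m|_1\rho=L\eta+\frac1{4C_0}.
\]
The map $y\mapsto m\cdot y$ sends Haar measure on $\T^n$ to Haar measure on $\T$. Hence $1/C_0\le 2L\eta+1/(2C_0)$, and so $\eta\ge(4C_0L)^{-1}\ge c|m|_1^{-n\nu}$.
\end{proof}

\begin{remark}
In \cite[\S5.3]{K20}, the vector $q\alpha$ is measured in an auxiliary basis $\bar Y_1,\dots,\bar Y_n$ of $\R^n$, and thresholds $\delta^{\sigma_i}$ with $\sigma_i>0$ and $\sum\sigma_i=1$ are allowed. The proof covers these variants. Replace the cube by the box $\{\sum s_i\bar Y_i\mid 0\le s_i\le\delta^{\sigma_i}\}$. For small $\delta$, its measure is a constant multiple of $\delta$ and its diameter is $O(\delta^{\sigma})$, where $\sigma=\min\sigma_i$. Taking $\delta^\sigma=c/|m|_1$ with $c$ small, and $L=\lceil\delta^{-\nu}\rceil$, gives the exponent $\nu/\sigma$. For equal weights this is again $n\nu$.
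\end{remark}

\begin{lemma}\label{lem:divisor}
Let $k\ge2$, and let $X$ be Diophantine of exponent $\tau$. There is a finite set $\mathcal Y\subset\n_{k-1}$ such that, for every vertical form $\lambda\ne0$, some $Y\in\mathcal Y$ satisfies
\[
|\lambda([X,Y])|\ge c|\lambda|^{-\tau}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal Y\subset\log\Gamma_{k-1}$ be a basis of $\n_{k-1}$. Since $[\n,\n_{k-1}]=\n_k$, there is $Y\in\mathcal Y$ for which the form $\ell(V)=\lambda([V,Y])$ on $\n$ is nonzero. It vanishes on $\n_2$, because $[\n_2,\n_{k-1}]=0$. If $V\in\log\Gamma$, then $\exp[V,Y]\in\Gamma_k$ by \eqref{eq:comm}, so $\ell(V)\in\Z$. Thus $\ell$ is horizontal. As $|\ell|\le C|\lambda|$, the Diophantine condition applied to $\ell$ gives the claim.
\end{proof}

\section{Mean square estimate}\label{sec:mean}

We now bound ergodic integrals in $L^2(M)$, first on one Fourier mode and then in general. In this section and the next, $X$ is Diophantine of exponent $\tau$, and
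\[
r=\lceil\tau/2\rceil+2 .
\]

\begin{lemma}\label{lem:mode}
For every vertical form $\lambda\ne0$, every smooth $f\in H_\lambda$ and every $T>0$,
\[
\norm{I_Tf}_0^2\le CT|\lambda|^\tau\norm{f}_2^2 .
\]
\end{lemma}

\begin{proof}
If $k=1$, then $\lambda$ is horizontal and $f\circ\phi^t=e(t\lambda(X))f$. The integral $\int_0^Te(t\lambda(X))\,dt$ is bounded in modulus both by $T$ and by $|\lambda(X)|^{-1}\le C|\lambda|^\tau$. The claim follows on multiplying these two bounds.

Let $k\ge2$. Take $Y$ from Lemma~\ref{lem:divisor}, and put
\[
b=\lambda([X,Y]),\qquad \kappa(t)=\langle f\circ\phi^t,f\rangle_{L^2}.
\]
For a function $g$ on $M$, write $g^u(x)=g(x\exp uY)$. Applying \eqref{eq:comm} to $tX$ and $uY$, and using $f\in H_\lambda$, we get $f^u\circ\phi^t=e(tub)\,(f\circ\phi^t)^u$. The map $g\mapsto g^u$ is unitary, so
\begin{equation}\label{eq:key}
\langle f^u\circ\phi^t,f^u\rangle=e(tub)\,\kappa(t).
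\end{equation}
Differentiating twice in $u$ at $u=0$ gives
\[
\langle (Y^2f)\circ\phi^t,f\rangle+2\langle (Yf)\circ\phi^t,Yf\rangle+\langle f\circ\phi^t,Y^2f\rangle=-(2\pi tb)^2\kappa(t).
\]
Since $Y$ lies in a fixed finite set, the left side has modulus at most $C\norm{f}_2^2$. Also $|\kappa(t)|\le\norm{f}_0^2$. Therefore
\begin{equation}\label{eq:decay}
|\kappa(t)|\le\frac{C\norm{f}_2^2}{1+b^2t^2},
\end{equation}
and
\[
\norm{I_Tf}_0^2=\int_0^T\!\!\int_0^T\kappa(t-t')\,dt\,dt'\le T\int_\R|\kappa(t)|\,dt\le\frac{CT}{|b|}\norm{f}_2^2 .
\]
Finally, $|b|^{-1}\le C|\lambda|^\tau$ by the choice of $Y$.
\end{proof}

\begin{proposition}\label{prop:mean}
For every $f\in C^\infty(M)$ of zero average and every $T>0$,
\[
\norm{I_Tf}_0^2\le CT\norm{f}_r^2 .
\]
\end{proposition}

\begin{proof}
We argue by induction on $k$. By \eqref{eq:parseval}, it suffices to prove the bound for each component $f_\lambda$, with a constant independent of $\lambda$. For $\lambda\ne0$ we have $|\lambda|\ge c$, so $|\lambda|^\tau\le C|\lambda|^{2p}$ with $p=\lceil\tau/2\rceil$. The bound then follows from Lemma~\ref{lem:mode} and \eqref{eq:freq}.

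It remains to treat $f_0$. If $k=1$, then $f_0=\int_Mf\,d\mu=0$. If $k\ge2$, then $f_0$ is the pull-back of a smooth zero-average function $f'$ on the $(k-1)$-step nilmanifold $M'$. We have $\norm{I_Tf_0}_0=\norm{I_Tf'}_0$. We also have $\norm{f'}_r\le C\norm{f_0}_r$, because the $V_i$ span $\n/\n_k$. The induction hypothesis, applied to $f'$, completes the proof.
\end{proof}

\begin{remark}
The following observation is not needed for the proof, but it shows that the exponent is sharp when $k\ge2$. Choose $\lambda\ne0$ and a smooth $f\ne0$ in $H_\lambda$; these exist because $N_k$ acts nontrivially on $M$. By \eqref{eq:decay}, the continuous function $\kappa$ is integrable, and $\kappa(0)>0$. Its Fourier transform is thus not identically zero, so $\int_\R e(tub)\kappa(t)\,dt\ne0$ for some $u$. The function $f^u\in H_\lambda$ has zero average, and by \eqref{eq:key},
\[
\frac1T\norm{I_Tf^u}_0^2=\int_{-T}^T\Bigl(1-\frac{|t|}T\Bigr)e(tub)\kappa(t)\,dt
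\]
has a nonzero limit as $T\to\infty$. Hence no bound $|I_Tf^u(x)|\le K(x)T^\theta$, with $K\in L^2(M)$ and $\theta<1/2$, can hold for almost all $x$ and all $T\ge1$.
\end{remark}

\section{Bounds on ergodic averages}\label{sec:bounds}

In this section we move the supremum over $f$, and then the supremum over $T$, inside the mean square estimate.

\subsection{Uniformity in the function}
Fix an integer $s>r+d/2$, and define
\[
A_T(x)=\sup\Bigl\{|I_Tf(x)| \Bigm| f\in C^\infty(M),\ \int_Mf\,d\mu=0,\ \norm{f}_s\le1\Bigr\}.
\]
From \eqref{eq:sob} and the additivity of the integral,
\begin{equation}\label{eq:subadd}
A_T(x)\le CT,\qquad A_{T+T'}(x)\le A_T(x)+A_{T'}(\phi^Tx).
\end{equation}

\begin{lemma}\label{lem:unif}
For every $T>0$, the function $A_T$ is measurable and $\norm{A_T}_0^2\le CT$.
\end{lemma}

\begin{proof}
Let $W$ be the Hilbert space obtained by completing the smooth zero-average functions in the norm $\norm{\cdot}_s$. By the Gram--Schmidt process, it has an orthonormal basis $(g_i)$ of smooth zero-average functions. A bounded linear functional $\omega$ on $W$ has squared norm $\sum_i|\omega(g_i)|^2$.

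Apply this to $\omega(f)=Df(x)$ with $D\in\mathcal D_r$. By \eqref{eq:sob}, we have $\sum_i|Dg_i(x)|^2\le C$ for all $x$. Integrating over $M$ and summing over $D$ gives $\sum_i\norm{g_i}_r^2<\infty$.

Now apply it to $\omega(f)=I_Tf(x)$. We get $A_T(x)^2=\sum_i|I_Tg_i(x)|^2$, which is measurable. By Proposition~\ref{prop:mean},
\[
\norm{A_T}_0^2=\sum_i\norm{I_Tg_i}_0^2\le CT\sum_i\norm{g_i}_r^2\le CT. \qedhere
\]
\end{proof}

\subsection{Uniformity in time}

\begin{proposition}\label{prop:max}
For every $\epsilon>0$ there is a positive function $K_\epsilon\in L^2(M)$ such that, for almost every $x\in M$ and all $T\ge1$,
\[
A_T(x)\le K_\epsilon(x)\,T^{\frac12+\epsilon}.
\]
\end{proposition}

\begin{proof}
For integers $j\ge0$ and $l\ge1$, attach to the dyadic interval $[(l-1)2^j,l2^j]$ the function $a_{j,l}=A_{2^j}\circ\phi^{(l-1)2^j}$, and put
\[
G(x)=\Bigl(\sum_{j\ge0}\sum_{l\ge1}\frac{a_{j,l}(x)^2}{(l2^j)^{1+\epsilon}}\Bigr)^{1/2}.
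\]
By Lemma~\ref{lem:unif} and the invariance of $\mu$,
\[
\norm{G}_0^2\le C\sum_{j\ge0}2^{-j\epsilon}\sum_{l\ge1}l^{-1-\epsilon}<\infty .
\]
Whenever $l2^j\le T$, the definition of $G$ gives $a_{j,l}(x)\le G(x)T^{(1+\epsilon)/2}$.

The binary expansion of $\lfloor T\rfloor$, read from the leading digit, splits $[0,T]$ into at most $1+\log_2T$ dyadic intervals and a remainder of length less than $1$. So, by \eqref{eq:subadd},
\[
A_T(x)\le(1+\log_2T)\,G(x)\,T^{\frac{1+\epsilon}2}+C\le C_\epsilon\bigl(1+G(x)\bigr)T^{\frac12+\epsilon}.
\]
We take $K_\epsilon=C_\epsilon(1+G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{lem:count}, $X$ is Diophantine of exponent $\tau=n\nu$, and the hypothesis on $s$ reads $s>r+d/2$. For every smooth zero-average $f$ we have $|I_Tf(x)|\le A_T(x)\norm{f}_s$. Apply Proposition~\ref{prop:max} and divide by $T$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
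For every positive integer $S$ and every $T\ge1$, we have $T^{-1/2}\le T^{-1/(3S)}$. Since $\mu$ is a probability measure, $L^2(M)\subset L^p(M)$ for $1\le p\le2$. Both assertions therefore follow from Theorem~\ref{main}.
\end{proof}

\end{document}
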